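# One quadratic equation with linear inequalities is in NP, and quadratic path queries are in NL

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is NP-complete to decide whether a quadratic equation in arbitrarily many unknowns has an integer solution satisfying given linear inequalities. In particular, this determines the complexity of Hilbert's tenth problem in degree two over the natural numbers. The upper bound follows from a structure theorem: a solvable instance has a solution of polynomial bit length, or a solution on a Pell conic in a plane of polynomial bit length. As a consequence, graph path queries can compare averages, variances or products of aggregated values, and can test them for equality, while keeping NL data complexity. This holds even though the shortest witnessing paths can be exponentially long.

## 1. Introduction

How much arithmetic can a graph query language support while its data complexity stays in NL? Barceló, Libkin, Lin and Wood [2], Figueira and Libkin [9], and Michaliszyn, Otop and Wieczorek [19] showed that *linear* constraints on sums along paths can be supported. The language of [19] can therefore compare the average of a label along a path with a constant. Asking whether two paths have the *same* average is a quadratic equation, which lies outside these results.

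Sums along paths range over semilinear sets. The obstacle is therefore the following classical problem.

> **QUAD.** Given $Q\in\mathbb Z[x_1,\dots,x_n]$ of degree at most two and a polyhedron $P$ defined by linear inequalities with integer coefficients, does $Q$ have a zero in $P\cap\mathbb Z^n$?

### Best previous results

- Siegel [25] proved decidability for $P=\mathbb R^n$. Grunewald and Segal [10] proved decidability in general, and in particular over $\mathbb N=\{0,1,\dots\}$.
- For two unknowns over $\mathbb N$, the problem is NP-hard (Manders and Adleman [17]) and in NP (Lagarias [14]). The least solution can have exponentially many digits.
- For nonsingular quadratic part and *no inequalities*, polynomial search bounds are due to Kornhauser [13] for $n\ge5$ and Dietmann [8] for $n=3,4$; see also [3].
- With one quadratic *inequality* in place of the equation, the problem is in NP (Del Pia, Dey and Molinaro [7]).

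To my knowledge, no complexity bound was known for QUAD in general, and membership in NP was open even for three unknowns over $\mathbb N$.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $n,H\ge2$, and let all coefficients of $Q$ and of the inequalities defining $P$ have absolute value at most $H$. If $Q$ has a zero in $P\cap\mathbb Z^n$, then at least one of the following holds.

- **(a)** It has such a zero with entries of absolute value at most $H^{n^C}$.
- **(b)** There are $a,u,v\in\mathbb Z^n$, with entries of absolute value at most $H^{n^C}$, such that $a+\mathbb Nu+\mathbb Nv\subseteq P$ and $Q(a+su+tv)=0$ has a solution $(s,t)\in\mathbb N^2$. The quadratic part of this binary equation has positive nonsquare discriminant.

The equations $x^2-5^{2k+1}y^2=-1$ show that (b) cannot be omitted [14]. Ari, Del Pia and Hildebrand [1] recently found a dichotomy of a similar kind for cubic optimization in dimension three.

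**Theorem 2.** QUAD is NP-complete. It is also decidable in nondeterministic space $n^{O(1)}\log H+O(\log(\text{input length}))$. In particular, it is in NL for fixed $n$ and unary coefficients.

A *one-quadric formula* is a formula over $\mathbb Z$ of the form
$$\varphi(X)=\exists Y\ \psi\big(X,Y,q(X,Y)\big),$$
where $q$ is one integer quadratic form and $\psi$ is any Boolean combination of linear inequalities. Let $\mathrm{PRA}^2$ be the query language PRA of [19], with its linear `HAVING` clause replaced by a one-quadric formula in the path sums. Section 8 gives details.

**Theorem 3.** With integer labels written in unary, as in [19], evaluation of $\mathrm{PRA}^2$ queries is NL-complete in data complexity and PSPACE-complete in combined complexity. The NL bound persists when truth values of such queries are used as auxiliary labellings, each subquery having its own quadratic form.

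### Method

If the quadratic part of $Q$ does not change sign on the recession cone of $P$, an elementary argument gives (a). Otherwise the cone contains a null direction, and we move a solution towards that direction.

Using the integral orthogonal group for this purpose goes back to Grunewald and Segal. The difficulty is to obtain a solution of polynomial bit length that lies in a prescribed residue class *and* a prescribed cone. For isotropic forms we use Eichler transvections and Linnik's theorem. For anisotropic ternary forms we use the spectral gap of Shimura curves; homogeneous dynamics was used for search bounds by Li and Margulis [15]. Anisotropic quaternary forms are sliced to ternary ones in a way that removes the spinor obstruction.

## 2. Conventions and tools

After doubling $Q$, write $Q(x)=q(x)+\ell(x)+c$, where $q(x)=x^{\mathsf T}Ax$ and $A$ is a symmetric integer matrix. Put $B(x,y)=x^{\mathsf T}Ay$.

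A vector $v\neq0$ is *null* if $q(v)=0$. The form is *isotropic* if it has a rational null vector. We write $|x|$ for the maximum norm, and $x\ge T$ if every coordinate is at least $T$. A vector is *positive* if all its coordinates are positive. The *orthant* is $\{x\ge0\}$.

**Short quantities.** Fix the parameters $n,H$ of Theorem 1. A number, vector or polynomial is *short* if its entries have absolute value at most $H^{n^{O(1)}}$. In each lemma, the constant implicit in the conclusion depends only on the constants implicit in the hypotheses. All auxiliary problems have at most $n$ variables. We compose only boundedly many such estimates, apart from one loop in Section 6, which is analysed explicitly. A solution that is merely assumed to exist is never assumed to be short.

We use Cramer's rule freely. For example, a nondegenerate subspace with a short integer basis $(b_i)$ has a short orthogonal integer basis. To see this, choose successively among the $b_i$ and $b_i+b_j$ a basis whose leading Gram minors are nonzero, and apply the determinantal Gram–Schmidt formulas.

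We use the Hasse–Minkowski and Witt theorems, and the following published results.

**(F1) Cassels and Meyer [4].** An isotropic integer form in $r$ variables has an integer null vector of norm at most $(3\sum|A_{ij}|)^{(r-1)/2}$. An indefinite form in at least five variables is isotropic.

**(F2) Linnik [16].** Each invertible residue class modulo $M\ge2$ contains a prime of size $M^{O(1)}$.

**(F3) Prescribed Hilbert symbols [24, Ch. III, Thm. 4].** Let $\delta\in\mathbb Q^\times$, and let $a_p\in\mathbb Q_p^\times$ be given for all places $p$, including $\infty$. Suppose the symbols $(a_p,\delta)_p$ are almost all $1$ and have product $1$. Then some $a\in\mathbb Q^\times$ has $(a,\delta)_p=(a_p,\delta)_p$ at every place.

**(F4) Spinor norms and strong approximation [20, 101:8 and 104:4].** Let $f$ be a nondegenerate indefinite rational ternary form, and let $\operatorname{sn}$ denote the spinor norm. Every rational square class is the spinor norm of an element of $SO(f,\mathbb Q)$.

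Moreover, suppose that $\tau_p\in SO(f,\mathbb Q_p)$ of spinor norm $1$ are given at finitely many primes. Then some $\tau\in SO(f,\mathbb Q)$ of spinor norm $1$ approximates them arbitrarily well and is integral at all other primes.

**(F5) Uniform mixing.** Let $\mathcal B$ be a quaternion division algebra over $\mathbb Q$, with an isomorphism $\mathcal B\otimes\mathbb R\cong M_2(\mathbb R)$. The norm-one group of a maximal order acts cocompactly on the hyperbolic plane, with coarea $\frac\pi3\prod_{p\mid\operatorname{disc}\mathcal B}(p-1)$ [27].

Let $\Gamma$ be a torsion-free congruence subgroup. Its first nonzero Laplace eigenvalue is at least $3/16$, by Selberg's theorem and the Jacquet–Langlands correspondence [23]. Ratner's estimate [21, 18] therefore gives absolute constants $C_0,\kappa>0$ such that, on $X=\Gamma\backslash PSL_2(\mathbb R)$,
$$\left|\int_X\phi(xa_t)\psi(x)\,dx-\frac{\int\phi\int\psi}{\operatorname{vol}X}\right|\le C_0e^{-\kappa t}\,\mathcal S(\phi)\,\mathcal S(\psi)\qquad(t\ge0)$$
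for smooth $\phi,\psi$. Here $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$, the Haar measure is fixed, and $\mathcal S$ is the $L^2$ Sobolev norm of order three for a fixed basis of the Lie algebra.

**(F6) Lagarias [14, Thm. 1.2].** Solvability of a binary quadratic equation in $\mathbb N^2$ is in NP.

The next two lemmas are standard.

**Lemma 4.** Let $P$ be defined by short integer inequalities. Each integer point of $P$ lies in a set $a+\mathbb Ng_1+\dots+\mathbb Ng_k\subseteq P$, where $a$ and the $g_i$ are short integer vectors, and the $g_i$ are linearly independent elements of the recession cone.

*Proof.* The polyhedron is the sum of the convex hull of short vectors and a cone generated by short integer vectors [22, §17.1]. Apply Carathéodory's theorem to the cone part, and absorb the fractional parts of the coefficients into $a$. ∎

**Lemma 5** (cf. Vavasis [26]). Let $q$ be a short form.

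1. If $q$ takes a negative value on the orthant, it does so at a short positive integer vector.
2. If $q\ge0$ on the orthant, then either $q$ has a short nonnegative integer null vector, or $q(x)\ge(\sum x_i)^2/S$ on the orthant for some short $S>0$.

*Proof.* Minimize $q$ on the simplex $x\ge0$, $\sum x_i=1$. Choose a minimizer with minimal support $I$. It satisfies
$$A_Ix_I=\lambda\mathbf 1,\qquad \sum_{i\in I}x_i=1.$$
This system in $(x_I,\lambda)$ is nonsingular. Otherwise there is $d\ne0$ supported on $I$ with $\sum d_i=0$ and $A_Id\in\mathbb R\mathbf 1$. Then $B(x,d)=q(d)=0$, and moving along $d$ gives a minimizer with smaller support.

So the minimizer is rational with a short common denominator. This proves (2), and gives a short nonnegative integer vector $u$ in (1). Replace $u$ by $ku+\mathbf 1$, with $k$ short and large enough. ∎

## 3. Forms that do not change sign

The decomposition along null rays below is in the spirit of [7].

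**Proposition 6.** Let $Q$ and $P$ have short integer data. Suppose that $q$ does not take both signs on the recession cone of $P$. If $Q$ has an integer zero in $P$, then it has a short one.

*Proof.* By Lemma 4, and by negating $Q$ if necessary, assume that $P$ is the orthant and $q\ge0$ there. Let $x$ be an integer zero in $P$.

*Step 1: separate the null directions.* Start with $y=x$. While there is a nonnegative null vector supported within $\operatorname{supp}y$, choose a short integer one by Lemma 5. Subtract from $y$ the largest real multiple of it that keeps $y\ge0$. Each step shrinks the support. Rounding down all coefficients at the end gives
$$x=a+\sum_{i=1}^k t_iv_i+\sum_{j\in J}s_je_j,\qquad k+|J|\le n.$$
Here $t_i,s_j\in\mathbb N$, the $e_j$ are unit vectors, and $a$ and the $v_i$ are short nonnegative integer vectors. The $v_i$ are null, and $q(\sum s_je_j)\ge(\sum s_j)^2/S_0$ for all $s\ge0$, with $S_0$ short.

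Regard $Q$ as a polynomial in $(t,s)$. For every $z\ge0$ we have $B(v_i,z)\ge0$, because $q(v_i+\varepsilon z)\ge0$ for all $\varepsilon>0$. So no $t_i^2$ occurs, and every quadratic monomial involving a $t_i$ has a nonnegative integer coefficient.

*Step 2: fix the variables with low values.* Let $L\geq 1$ be a short bound on the linear coefficients, and put $T=2L+2$. Fix, at their present values, all variables whose values are below $T$. The linear coefficient of each remaining $t_i$ can only increase, so it is at least $-L$.

Call a remaining $t_i$ *free* if it now occurs in no quadratic monomial. Let $z$ be the tuple of all other remaining variables. The equation becomes
$$F(z)+\sum_{i\text{ free}}\gamma_it_i=0.$$
We claim that, for some short $S$,
$$F(z)\ge\sum_j z_j-S\qquad\text{whenever }z\ge T.\tag{1}$$
Each non-free $t_i$ occurs in a monomial $t_iz_j$ with coefficient at least $1$, and $t_iz_j\ge\frac T2(t_i+z_j)$. Hence the terms of $F$ involving $t$-variables sum to at least $(T/2-L)\sum t_i=\sum t_i$, with the sums taken over non-free $t_i$. The terms involving only $s$ are controlled by the quadratic lower bound from Step 1. This proves (1).

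*Step 3: reduce the solution.* Set to zero the free variables with $\gamma_i=0$. If all other $\gamma_i$ are positive, (1) bounds every variable.

Otherwise, say $\gamma_1=-\gamma<0$. The equation reads
$$\gamma t_1=R,\qquad R:=F(z)+\sum_{i\text{ free},\ i\ne1}\gamma_it_i.$$
It suffices to make the variables of $R$ short while keeping $R\ge0$ and $\gamma\mid R$.

First reduce modulo $\gamma$ each free variable of $R$ with $\gamma_i<0$. This preserves both conditions. By (1), as long as $z\ge T$, we now have
$$R\ge\sum_j z_j+\sum_{\gamma_i>0}t_i-S'$$
with $S'\geq 0$ short. While a variable on the right exceeds $S'+T+\gamma$, subtract $\gamma$ from it. This preserves $z\ge T$, $R\ge0$ and $\gamma\mid R$. At the end all variables of $R$ are short, and so is $t_1=R/\gamma$. ∎

## 4. Approximate zeros deep in the orthant

**Lemma 7.** Let $Q$ be short. Suppose that $q$ takes both signs on the orthant and is not a product of two rational linear forms. Let $M,T\ge1$ be short integers. Then every residue class of vectors modulo $M$ contains a short $z$ with
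$$z\ge T\,(1+|Q(z)|).$$

*Proof.* Choose short positive integer vectors $u,u'$ with $q(u)>0>q(u')$. Put $\Delta=B(u,u')^2-q(u)q(u')>0$.

We may assume that $\Delta$ is not a square. If $q$ has rank two, this follows from the hypothesis. If the rank is larger and $\Delta$ is a square, choose a short integer vector $e$ orthogonal to $u,u'$ with $q(e)\ne0$. Replace $u'$ by $ku'+e$, where $k>|q(u)q(e)|$ is short and large enough to preserve positivity and the sign of $q$. The new discriminant $k^2\Delta-q(u)q(e)$ differs from the square $k^2\Delta$ by a nonzero amount less than $k$. It is therefore not a square.

Let $\theta>0>\theta'$ be the roots of $q(Xu+u')$. They and their reciprocals are short. Let $a\ge0$ be a short representative of the given class, and put $z=a+Msu+Mtu'$. Completing the square gives
$$Q(z)=M^2q(u)\,(s-\theta t-\eta)(s-\theta't-\eta')+c',$$
with short real numbers $\eta,\eta',c'$.

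Let $1/\delta\ge2$ and $t_0\geq1$ be short integers, to be chosen. Dirichlet's approximation theorem gives integers $j,k$ with $1\le k\le1/\delta$ and $\varepsilon:=|j-k\theta|\le\delta$. Since $\Delta$ is not a square,
$$1\le|q(ju+ku')|=q(u)\,\varepsilon\,|j-k\theta'|.$$
So $1/\varepsilon$ is short.

As $t$ runs through $t_0,t_0+k,\dots$, the number $\theta t+\eta$ moves around $\mathbb R/\mathbb Z$ in steps of length $\varepsilon$. Hence there are short integers $s$ and $t\ge t_0$ with $|s-\theta t-\eta|\le\delta$.

For $t_0$ large enough we have $s\ge0$, and so $z\ge t$. Also $|Q(z)|\le S\delta t+|c'|$, with $S$ short and independent of $\delta$ and $t_0$. Choose $\delta\le1/(2ST)$ and $t_0\ge2T(1+|c'|)$. ∎

## 5. Short solutions in a prescribed class and cone

**Proposition 8.** Let $q$ be a short nondegenerate form in $r\ge3$ variables that takes both signs on the orthant. Let $m$, $M\ge1$ and $T\ge1$ be short integers. Suppose that $y\in\mathbb Z^r\setminus\{0\}$ satisfies $q(y)=m$. Assume also:

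> **(S)** If $r=3$, $m\neq0$ and the real surface $q=m$ has two sheets, then $mB(y,v)>0$ for every real null vector $v\ge0$.

Then there is a short integer vector $y'\equiv y\pmod M$ with $q(y')=m$ and $y'\ge T$.

The statement is unchanged if we negate both $q$ and $m$. We may also replace $M$ by any short multiple.

We will change basis as follows. Let $U$ be a short nonsingular integer matrix. Put $D=|\det U|$ and $z=DU^{-1}y\in\mathbb Z^r$. If $z'\equiv z\pmod{DM}$ and $q(Uz')=D^2m$, then $y'=Uz'/D$ is an integer solution congruent to $y$ modulo $M$. After such a change we rename the new right-hand side and modulus $m$ and $M$.

By (F1), there are three cases: $q$ is isotropic, or anisotropic with $r=3$, or anisotropic with $r=4$. In the last two cases $m\ne0$.

### 5.1 Isotropic forms

**Lemma 9.** Let $f(w)=\sum_{i=1}^kf_iw_i^2$, where $k\geq 1$, the $f_i$ are short nonzero integers, and $f_1>0$. Let $m$ and $M\geq1$ be short integers. Suppose that
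$$\alpha\beta-f(w)=m\tag{2}$$
has a nonzero integer solution, with $\alpha>0$ in the case $k=1$, $m>0$. Then (2) has a short integer solution that is congruent to it modulo $M$ and has $\alpha>0$.

*Proof.* Enlarge $M$ to be divisible by $4\prod f_i$, and by $4m\prod f_i$ if $m\ne0$.

We may assume that the gcd $d$ of the coordinates of the solution divides $M$. If $m\ne0$, this follows from $d^2\mid m$. If $m=0$, divide the solution by $d$, treat the resulting primitive solution, and multiply the answer by the representative of $d$ modulo $M$ in $[1,M]$.

*Step 1: control the part of $\alpha$ at primes dividing $M$.* For $h\in M\mathbb Z^k$ put
$$\alpha(h)=\alpha+2\sum_i f_iw_ih_i+\beta f(h).$$
Then $(\alpha(h),\beta,w+\beta h)$ is a congruent solution of (2). If $k=1$ and $m>0$, then $\beta>0$, and so $\alpha(h)>0$.

Evaluating at $h=0$ and $h=\pm Me_i$ shows that the gcd of all values $\alpha(h)$ divides
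$$\alpha,\qquad 4Mf_iw_i\ \ (1\le i\le k),\qquad 2M^2f_1\beta.$$
It therefore divides $M^3d$, and hence $M^4$.

For each prime $p\mid M$, choose $h_p\in M\mathbb Z^k$ with $\operatorname{ord}_p\alpha(h_p)\le4\operatorname{ord}_pM$. Choose $h\equiv h_p\pmod{p^{5\operatorname{ord}_pM}}$ for all these primes. Passing to the corresponding solution, we may assume that
$$\alpha=g\alpha_1,\qquad g>0,\qquad g\mid M^4,\qquad\gcd(\alpha_1,M)=1.$$

*Step 2: choose a short prime to replace $\alpha_1$.* By (F2), there is a short prime $p\equiv\alpha_1\pmod M$. We claim that $f\equiv-m\pmod p$ is solvable.

This is trivial if $m=0$. It holds if $k\ge2$, because a nondegenerate binary form over $\mathbb F_p$ represents every element.

Suppose that $k=1$ and $m\ne0$, and put $\delta=-mf_1$. By (2), $\delta$ is a square modulo $|\alpha_1|$. The Jacobi symbol $(\delta/\cdot)$ defines a Dirichlet character $\chi$ modulo $4|\delta|$, with $\chi(-1)=\operatorname{sgn}\delta$ and $\chi(|\alpha_1|)=1$. Either $\alpha_1>0$, or $m<0$ and hence $\delta>0$. In both cases $\chi(p)=\chi(\alpha_1)=1$. This proves the claim.

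*Step 3: assemble the solution.* Choose a short $w^*\equiv w\pmod{gM}$ with $f(w^*)\equiv-m\pmod p$. Put
$$\alpha^*=gp,\qquad\beta^*=\frac{f(w^*)+m}{gp}.$$
Since $f(w^*)+m\equiv g\alpha_1\beta\pmod{gM}$, the number $\beta^*$ is an integer and
$$p\beta^*\equiv\alpha_1\beta\equiv p\beta\pmod M.$$
So $(\alpha^*,\beta^*,w^*)$ is the required solution. ∎

*Proof of Proposition 8 for isotropic $q$.* We first find a short positive integer null vector. If $v_0$ is null and $B(z,v_0)\ne0$, then
$$2B(z,v_0)\,z-q(z)\,v_0\tag{3}$$
is null. Take a short $v_0$ from (F1). Let $z$ run through a basis of $\mathbb Q^r$ consisting of $0/1$ vectors not orthogonal to $v_0$. Together with $v_0$, the vectors (3) form a spanning family of short integer null vectors. Let $S$ bound their norms.

Lemma 7, applied to $Q=q$, gives a short $z\ge S(1+|q(z)|)$. By nondegeneracy, some member of the family is not orthogonal to $z$. Using that member as $v_0$ in (3) gives, up to sign, a short positive integer null vector $v$.

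Choose $v'$ in the family with $B(v,v')\ne0$. Choose a short orthogonal integer basis $b_1,\dots,b_{r-2}$ of $\langle v,v'\rangle^\perp$. Negating $(q,m)$ if necessary, assume $q(b_1)<0$. Change basis, writing
$$Dy=\alpha_0v'+\beta v+\sum_i w_ib_i.$$
Put $\alpha=2B(v,v')\alpha_0=2B(Dy,v)$, and multiply the modulus by $2|B(v,v')|$. The equation takes the form (2), with $f_i=-q(b_i)$. If $r=3$ and $m>0$, the surface has two sheets and (S) gives $\alpha>0$.

Lemma 9 now gives a short congruent solution $(\alpha,\beta,w)$ with $\alpha>0$. For every $t\in M\mathbb Z$,
$$\big(\alpha,\ \ \beta+2f_1w_1t+\alpha f_1t^2,\ \ w+\alpha te_1\big)$$
is another congruent solution. In the original coordinates it equals
$$y_0+ty_1+t^2(\alpha f_1/D)\,v,$$
with $y_0,y_1$ short. Since $v\ge1$, a sufficiently large short $t$ makes every coordinate at least $T$. ∎

### 5.2 Anisotropic ternary forms

Together with Lemma 5, the following lemma proves this case of Proposition 8.

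**Lemma 10.** Let $q$ be a short anisotropic ternary form. Let $u,u'$ be short positive integer vectors with $q(u)q(u')<0$, and let $v=\theta u+u'$ be the null vector with $\theta>0$. Let $m\ne0$ and $M,T\geq 1$ be short integers, and let $y\in\mathbb Z^3$ satisfy $q(y)=m$. If the surface $q=m$ has two sheets, assume $mB(y,v)>0$.

Then there is a short $y'\equiv y\pmod M$ with $q(y')=m$ and $y'\ge T$.

*Proof.* Normalize the sign so that $q$ has one positive and two negative eigenvalues. Let $G$ be the identity component of $SO(q,\mathbb R)$.

*Step 1: a congruence group of short covolume.* In a short orthogonal basis, write $q=a_1x_1^2+a_2x_2^2+a_3x_3^2$ with $a_1,a_2<0<a_3$. Let $\mathcal B$ be the quaternion algebra with
$$i^2=-a_2a_3,\qquad j^2=-a_1a_3,\qquad ij=-ji.$$
The pure quaternion $a_1x_1i+a_2x_2j+x_3ij$ has reduced norm $a_1a_2a_3\,q(x)$. So $\mathcal B$ is a division algebra that splits over $\mathbb R$. Conjugation on pure quaternions identifies its real norm-one group modulo $\pm1$ with $G$.

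Put $\mathcal O=\mathbb Z+\mathbb Zi+\mathbb Zj+\mathbb Zij$ and
$$\Gamma=\{\gamma\in1+N\mathcal O:\operatorname{nrd}\gamma=1\}.$$
In the basis $i,j,ij$, this group acts by integer matrices congruent to $I$ modulo $N$. The transition matrix to the original coordinates and its inverse have short denominators. We can therefore choose a short $N\ge3$ such that, in the original coordinates, $\Gamma$ acts by integer matrices congruent to $I$ modulo $M$. Every $\gamma y$ is then an integer solution congruent to $y$.

If $\gamma=1+N\xi\in\Gamma$ and $\gamma\ne1$, then $\operatorname{nrd}\xi$ is a nonzero integer, and
$$|\operatorname{tr}\gamma|=|2-N^2\operatorname{nrd}\xi|\ge7.\tag{4}$$
In particular, $\Gamma$ is torsion-free and embeds in $G$.

Let $\mathcal O'\supseteq\mathcal O$ be a maximal order, and let $k$ be the index of $\mathcal O$ in it. The reduced discriminant of $\mathcal O$ is $4a_1a_2a_3^2=k\cdot\operatorname{disc}\mathcal B$, so both factors are short. The group $\Gamma$ contains the principal congruence subgroup of level $kN$ of the norm-one group of $\mathcal O'$. That subgroup has index at most $(kN)^4$. Hence (F5) applies, and $X=\Gamma\backslash G$ has short volume.

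*Step 2: real coordinates.* Let $\theta'$ be the other root of $q(Xu+u')$, and put $\Delta=B(u,u')^2-q(u)q(u')$. Then $B(v,\theta'u+u')=-2\Delta/q(u)$. Rescaling $\theta'u+u'$, and rescaling a short integer vector orthogonal to $u,u'$, gives short real vectors $v',e$ with
$$q(\alpha v'+\beta v+we)=\alpha\beta-w^2.$$

Use these coordinates to identify $G$ with one fixed copy of $PSL_2(\mathbb R)$, in which
$$a_t(\alpha,\beta,w)=(e^{-t}\alpha,\ e^t\beta,\ w).$$
This amounts to a choice of the isomorphism in (F5).

The group $G$ is transitive on each connected component of $q=m$. For $m<0$ there is one component. For $m>0$ there are two, distinguished by the sign of $\alpha=2B(\cdot,v)$. By hypothesis, we can therefore write $y=gy_0$, where $g\in G$ and $y_0$ has coordinates $(m,1,0)$. No bound on $g$ is needed.

*Step 3: mixing.* Let $\Omega$ be the $\delta$-neighbourhood of the identity in $G$. Take $\delta$ below a suitable absolute constant, with $1/\delta$ short. By (4) and the conjugation invariance of the trace, both $b\mapsto\Gamma b$ and $b\mapsto\Gamma gb$ are injective on $\Omega$.

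Take nonnegative bump functions $\psi$ and $\phi$ on these two images, each of integral $1$ and Sobolev norm $\delta^{-O(1)}$. By (F5), their correlation is positive once
$$e^{\kappa t}>\delta^{-O(1)}\operatorname{vol}X.$$
For every such $t$ there are $b,b'\in\Omega$ and $\gamma\in\Gamma$ with $\gamma g=ba_tb'^{-1}$. Consequently, in the original coordinates,
$$\gamma y=ba_tb'^{-1}y_0=e^t\Big(v+O\big(S|m|(\delta+e^{-t})\big)\Big),$$
where $S=\max(|v|,|v'|,|e|)$ and the implied constant is absolute.

Choose $1/\delta$, and then $e^t\ge2T$, short and large enough that the correlation is positive and the error term has norm at most $1/2$. Since $v\ge1$, the vector $y'=\gamma y$ is short and satisfies $y'\ge T$. ∎

### 5.3 Anisotropic quaternary forms

Integral ternary equations can fail the local–global principle. The next lemma says that one suitable prime removes the obstruction, on each real component separately. Its proof is the classical spinor-genus argument of Eichler and Kneser, applied to a lattice coset.

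**Lemma 11.** Let $f$ be a nondegenerate indefinite integer ternary form, and let $\mu\ne0$ be an integer. Put $\mathcal C=w_0+M\mathbb Z^3$ and $\mathcal C_p=w_0+M\mathbb Z_p^3$, where $w_0\in\mathbb Z^3$. Suppose that

- $f=\mu$ is solvable in $\mathcal C_p$ for every prime $p$, and
- $\operatorname{ord}_{p_0}\mu=1$ for some prime $p_0\nmid2M\det f$.

Then every connected component of the real surface $f=\mu$ meets $\mathcal C$.

*Proof.* By Hasse–Minkowski there is a rational $y$ with $f(y)=\mu$. Replacing $y$ by $-y$ if necessary, put it on the desired component. By Witt's theorem, choose $g_p\in SO(f,\mathbb Q_p)$ with $g_py\in\mathcal C_p$, taking $g_p=1$ for almost all $p$.

Put $\delta=-\mu\det f$. The form on $y^\perp$ is equivalent to a multiple of $X^2-\delta Y^2$. So the spinor norms of the $p$-adic rotations fixing $y$ are exactly the classes $a$ with $(a,\delta)_p=1$.

At $p_0$ the number $\delta$ has odd valuation, so a nonsquare unit $\epsilon$ has $(\epsilon,\delta)_{p_0}=-1$. The form $f$ is unimodular at $p_0$ and represents both $1$ and $\epsilon$ over $\mathbb Z_{p_0}$. The product of the two corresponding reflections has spinor norm $\epsilon$ and preserves $\mathcal C_{p_0}=\mathbb Z_{p_0}^3$. Multiplying $g_{p_0}$ on the left by this product if necessary, we arrange that
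$$\prod_{p<\infty}(\operatorname{sn}g_p,\delta)_p=1.$$

By (F3), some $a\in\mathbb Q^\times$ has $(a,\delta)_p=(\operatorname{sn}g_p,\delta)_p$ for every prime $p$, and $(a,\delta)_\infty=1$. We may take $a>0$. This is automatic if $\delta<0$, and if $\delta>0$ we may multiply $a$ by $-\delta$.

By (F4), choose $h\in SO(f,\mathbb Q)$ of spinor norm $a$. For each $p$, choose a rotation $\sigma_p$ fixing $y$ with $\operatorname{sn}(g_p\sigma_p)=a$. Then $\tau_p=g_p\sigma_ph^{-1}$ has spinor norm $1$ and sends $hy$ into the open set $\mathcal C_p$.

Outside a finite set of primes, $hy\in\mathcal C_p=\mathbb Z_p^3$. Apply strong approximation on that finite set. We obtain a rational rotation $\tau$ of spinor norm $1$ with $\tau hy\in\mathcal C_p$ for all $p$. Hence $\tau hy\in\mathcal C$.

Finally, $\tau h$ has positive real spinor norm, so it lies in the identity component of $SO(f,\mathbb R)$. Thus $\tau hy$ is on the same component as $y$. ∎

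*Proof of Proposition 8 for anisotropic $q$ with $r=4$.* Choose short positive integer vectors $b_1,b_2$ with $q(b_1)>0>q(b_2)$. Choose a short orthogonal integer basis $e,b_4$ of their orthogonal complement. Let $b_3$ be $e$ plus a short multiple of $b_1$, large enough that $b_3$ is positive.

In the basis $b_1,\dots,b_4$ the equation becomes
$$f(w)+cs^2=m,$$
where $f$ is an anisotropic ternary form that takes both signs on the orthant. Let $(w_0,s_0)$ be the given solution. Enlarge $M$ to a multiple of $8\,c\,m\,f(e_1)\det f$.

We shall find a short $s\equiv s_0\pmod M$ such that $\mu=m-cs^2$ satisfies the hypotheses of Lemma 11. This suffices. Lemma 11 then gives a solution of $f=\mu$ in the class of $w_0$, on the sheet required by Lemma 10. Lemma 10 gives a short solution $w\ge T'$ in that class, for any short $T'$. Since $b_1,b_2,b_3$ are positive and $s$ is already fixed, a large enough $T'$ gives $y'\ge T$.

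*Primes dividing $M$.* Let $k=\operatorname{ord}_pM\geq1$, so that $k\ge3$ if $p=2$. Every element of $1+p^{2k}\mathbb Z_p$ has a square root in $1+p^k\mathbb Z_p$, and we always take such a root.

We first find a $p$-adic solution $(w_p,s_p)\equiv(w_0,s_0)\pmod{p^k}$ with $\operatorname{ord}_pf(w_p)\le7k$. If $(w_0,s_0)$ does not already qualify, put $h=p^{3k}e_1$. The identity
$$f(w_0+h)+f(w_0-h)=2f(w_0)+2p^{6k}f(e_1)$$
shows that one choice of $w_p=w_0\pm h$ has $\operatorname{ord}_pf(w_p)\le7k$. We have $f(w_p)\equiv f(w_0)\equiv0\pmod{p^{3k}}$ and $\operatorname{ord}_pm\le k$. Hence
$$\rho=\frac{m-f(w_p)}{m-f(w_0)}\in1+p^{2k}\mathbb Z_p,$$
and we take $s_p=s_0\sqrt\rho$.

Now require $s\equiv s_p\pmod{p^{9k}}$. Then $\mu/f(w_p)\in1+p^{2k}\mathbb Z_p$, and $\sqrt{\mu/f(w_p)}\;w_p$ solves $f=\mu$ in $\mathcal C_p$.

*Other primes.* Here $p$ is odd and $f$ is a unimodular ternary form. It splits off a hyperbolic plane, so it represents every element of $\mathbb Z_p$.

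*The prime $p_0$.* By (F2), take a short prime $p_0\equiv1\pmod M$. By quadratic reciprocity, $m$ and $c$ are nonzero squares modulo $p_0$. So $m-cs^2$ has a simple root modulo $p_0$. Some lift of this root modulo $p_0^2$ has $\operatorname{ord}_{p_0}(m-cs^2)=1$.

All the conditions on $s$ are met by one residue class modulo $M^9p_0^2$, and this class has a short representative. ∎

This completes the proof of Proposition 8.

## 6. Proof of Theorem 1

We make a sequence of short affine integer substitutions, each mapping the nonnegative integer vectors into the previous feasible region. Both alternatives of the theorem transfer back along such substitutions. By Lemma 4, we may start with a short polynomial $Q$ and a zero $x\in\mathbb N^r$, where $r\le n$.

**Removing translation symmetries.** Suppose that some $w\ne0$ satisfies $Aw=0$ and $\ell(w)=0$. Let $H_1\geq1$ bound the entries of $A$, and let $L\ge1$ bound the coefficients of $\ell$. Only one row of this linear system involves $\ell$. So we can choose an integer solution with
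$$|w|\le n!\,H_1^nL$$
and with a positive entry.

Subtract $w$ from $x$ as often as nonnegativity allows. This does not change the value of $Q$. Afterwards some $x_i<w_i$, and we fix that variable at its value.

The new quadratic matrix is a submatrix of $A$, so $H_1$ still bounds it. The new linear coefficients are at most $(1+2\,n!\,H_1^{n+1})L$. Thus each round multiplies $L$ by the same short factor. After at most $n$ rounds, all fixed values and all coefficients are still short, and no such $w$ remains.

We now take the first of the following cases that applies.

**Case 1: $q$ does not take both signs on the orthant.** Proposition 6 gives (a).

**Case 2: $q$ is a product of two rational linear forms.** By Gauss's lemma the factors may be taken integral, and they are then short. Add two weak inequalities fixing their signs as at $x$. The form $q$ does not change sign on the resulting cone, so Proposition 6 gives (a).

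**Case 3: $q$ is degenerate.** There is a short integer $w\in\ker A$ with $M:=\ell(w)>0$. By Lemma 7, choose a short $z\equiv x\pmod M$ with $z\ge|w|(1+|Q(z)|)$. Then $M\mid Q(z)$, and
$$z-\frac{Q(z)}M\,w$$
is a short nonnegative integer zero of $Q$.

**Case 4: $q$ is nondegenerate and $r=2$.** Since Cases 1 and 2 do not apply, its discriminant is positive and not a square. This is (b).

**Case 5: $q$ is nondegenerate and $r\ge3$.** Write $Q(X)=q(X-x_0)+Q(x_0)$, where $x_0$ is the rational centre. Put
$$M=2|\det A|,\qquad y=M(x-x_0)\in\mathbb Z^r,\qquad m=-M^2Q(x_0).$$
Then $q(y)=m$. If $y=0$, then $x=x_0$ is short. Otherwise, if (S) holds, apply Proposition 8 with $T\ge M|x_0|$. The vector $x_0+y'/M$ is a short nonnegative integer zero of $Q$.

It remains to arrange (S) when $r=3$ and the surface has two sheets. Normalize so that $m>0$. Then $q$ has exactly one positive eigenvalue, and $\{q>0\}$ consists of two opposite open convex cones. Choose a short integer vector $e$ in the one that contains $y$. Thus $q(e)>0$ and $B(e,y)>0$.

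Apply Lemma 4 to the point $x$ of the polyhedron
$$\{X\ge0:\ B(e,X-x_0)\ge0\}.$$
If there are at most two generators, run the proof on the resulting instance. It ends in Cases 1–4.

If there are three generators, we have the same real surface in new affine coordinates. Every null vector $v$ in the new orthant satisfies $B(e,v)\ge0$. It therefore lies on the boundary of the cone containing $e$ and $y$, and so $B(y,v)>0$. Thus (S) holds in the new coordinates, and either Case 1 or the first part of Case 5 gives (a). ∎

## 7. Proof of Theorem 2

**NP-completeness.** In case (a), guess the zero. In case (b), guess $a,u,v$, check that $a\in P$ and that $u,v$ lie in the recession cone, and use (F6).

Hardness holds over both $\mathbb N$ and $\mathbb Z$, because
$$\sum_i(x_i^2-x_i)+\Big(\sum_i a_ix_i-b\Big)^2=0$$
expresses Subset Sum.

**The space bound.** The guesses and checks above fit in the stated space. It remains to replace (F6) by the following lemma. Its proof is a walk in Conway's topograph [5].

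**Lemma 12.** Let $F\in\mathbb Z[s,t]$ be quadratic, with coefficients of absolute value at most $K\geq2$. Suppose that its quadratic part has positive nonsquare discriminant. Then solvability of $F=0$ in $\mathbb N^2$ is decidable in nondeterministic space $O(\log K)$.

*Proof.* After doubling and completing the square, we must find $y\in\mathbb Z^2$ with
$$q(y)=m,\qquad y\equiv\xi\pmod M,\qquad y_1\ge\xi_1,\quad y_2\ge\xi_2,$$
where all data have size $K^{O(1)}$.

If some $y_i\le0$, then $y_i$ has size $K^{O(1)}$. So does the other coordinate, since both diagonal coefficients of $q$ are nonzero. Such solutions can be guessed directly.

Otherwise, the Euclidean algorithm gives $y=gU\binom11$, where $g\geq1$, $g^2\mid m\ne0$, and $U$ is a product of the matrices
$$\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
For a prefix $V$ of this product, write $q(Vz)=az_1^2+2bz_1z_2+cz_2^2$. The number $\Delta=b^2-ac$ does not depend on $V$, and $ac\neq0$. This form represents $m$ at a positive integer vector. We claim that its coefficients have size $K^{O(1)}$.

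- If $ac<0$, they are bounded by $\Delta$.
- If $a,b,c$ have the same sign, they are bounded by $|m|$.
- Otherwise $a,c$ have one sign and $b$ has the other. The form for the preceding prefix has coefficients $(a,\ b-a,\ a-2b+c)$, or the symmetric triple. It has the same sign pattern and a larger $|b|$. By induction, $|b|$ is at most its initial value, and $0<ac<b^2$.

The machine guesses $g$ and then the factors of $U$, one at a time. It stores:

- the triple $(a,b,c)$, rejecting if the bound is exceeded;
- the matrix $V$ modulo $M$;
- the entries of $V$, truncated at $|\xi|+1$.

Truncation is valid because the entries are nonnegative and are only ever added. These data suffice to test all the required conditions on $gV\binom11$, and they occupy $O(\log K)$ bits. ∎

Apply the lemma with $K=H^{n^{O(1)}}$. This proves Theorem 2. ∎

**Corollary 13.** The following problems are NP-complete, with numbers written in binary.

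1. Satisfiability of one-quadric formulas.
2. The knapsack problem $g_1^{x_1}\cdots g_k^{x_k}=g$, $x\in\mathbb N^k$, for matrices in the Heisenberg group $H_3(\mathbb Z)$.

*Proof.* For (1), introduce an unknown $Z$ with $Z=q(X,Y)$, and guess the truth values of the linear inequalities. For (2), comparing matrix entries gives two linear equations and one quadratic equation. This is the reduction by which König, Lohrey and Zetzsche [11] proved decidability. Both problems contain integer knapsack. ∎

## 8. Path queries

In the model of [19], a database is a finite set of nodes with integer-valued labellings. A PRA query quantifies over paths and imposes endpoint and regular constraints on them. It then tests linear inequalities in the sums
$$\lambda[\pi_1,\dots,\pi_k]=\sum_i\lambda(\pi_1[i],\dots,\pi_k[i]).$$
In $\mathrm{PRA}^2$, this last test is any one-quadric formula in these sums.

For example, write $|\pi|$ for the sum of the constant labelling $1$. Any comparison of the averages of $\lambda$ along $\pi$ and $\rho$ uses the single form
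$$\lambda[\pi]\,|\rho|-\lambda[\rho]\,|\pi|.$$
One form also suffices to say that a variance equals a given rational number, that two labels are uncorrelated along a path, or that cost times duration lies in a given interval.

We need a bounded semilinear decomposition of the kind proved by Kopczyński and To [12]. We include a proof because the witnessing walks matter.

**Lemma 14.** Consider a digraph with $N$ vertices and edge weights in $\{-W,\dots,W\}^d$, where $W,d\ge1$. The weight of any walk can be written as
$$a+t_1p_1+\dots+t_kp_k,\qquad k\le d,\quad t_i\in\mathbb N.$$
Here $a$ is the weight of a walk with the same endpoints and of length $(2dNW)^{O(d)}$. Each $p_i$ is the weight of a cycle of length at most $N$ that meets this walk.

*Proof.* Cut the walk at the first visit to each vertex, and remove simple cycles from each piece. What remains is a walk of length at most $N^2$ that visits the same vertices. Group the removed cycles by weight. There are at most $(2NW+1)^d$ weights.

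Call a weight *frequent* if its multiplicity is at least $\Lambda=d!\,(NW)^d$. If the frequent weights are linearly dependent, they satisfy an integer relation with coefficients of absolute value at most $\Lambda$, one of them positive. Subtract this relation from the multiplicities until some frequent weight ceases to be frequent. The multiplicities stay nonnegative, the total weight is unchanged, and no new weight becomes frequent.

Eventually at most $d$ weights are frequent. Insert all cycles with the other weights into the walk. ∎

*Proof of Theorem 3.* Let $\mathcal Q$ be the query, and let $n_0$ be the size of the database together with any input paths. Guess the values of the node variables.

Use the product graph, or *answer graph*, of [19, §8]. A vertex records the nodes around the current position of each path, the states of the automata for the regular constraints, and the position in the input paths. Walks from a source to a target correspond to tuples of paths satisfying the non-arithmetical constraints. Weight each step by its contributions to the $d$ sums occurring in $\varphi$. Vertices and weights can be stored, and adjacency can be tested, in space $|\mathcal Q|^{O(1)}\log n_0$.

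Guess $k\le d$ vertices $z_1,\dots,z_k$. Guess, step by step, a source-to-target walk through all of them and a closed walk at each $z_i$, within the length bounds of Lemma 14. Keep only their weights $a,p_1,\dots,p_k$.

Every vector $a+\sum t_ip_i$ with $t\in\mathbb N^k$ is the weight of a source-to-target walk. By Lemma 14, every such weight arises for some guess. It remains to decide
$$\exists t\in\mathbb N^k\quad\varphi\Big(a+\sum_i t_ip_i\Big).$$
Guessing the truth values of the linear inequalities turns this into an instance of QUAD. It has $O(|\mathcal Q|)$ unknowns and inequalities, and its coefficients have $|\mathcal Q|^{O(1)}\log n_0$ bits.

By Theorem 2, the whole computation takes nondeterministic space $|\mathcal Q|^{O(1)}\log n_0$. This gives NL for a fixed query, and PSPACE in general by Savitch's theorem. The matching lower bounds hold already without arithmetic [19].

Finally, NL is closed under complement. So the truth value of a fixed subquery at a tuple of nodes can be recomputed whenever it is needed. Induction on the nesting of a fixed query gives the last assertion. ∎

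**Witnesses can be exponentially long.** The NL algorithm of [19] guesses a witnessing walk of polynomial length. No such algorithm can prove Theorem 3.

Take three nodes $A,B,C$, with edges $A\to B\to C$ and loops at $B$ and $C$. Give them the label vectors
$$(0,0,0,1),\qquad(1,0,0,1),\qquad(0,1,D,0),\qquad\text{where }D=5^{2k+1}.$$
Consider the fixed query asking for a path $\pi$ from $A$ to $C$ with
$$\lambda_1[\pi]/\lambda_2[\pi]=\lambda_3[\pi]/\lambda_4[\pi].$$
If $\pi$ visits $B$ exactly $x$ times and $C$ exactly $y$ times, the condition is
$$(2x+1)^2-4Dy^2=1,\qquad x,y\ge1.$$
This Pell equation is solvable. Each solution satisfies $2x+1+2\cdot5^ky\sqrt5=(9+4\sqrt5)^j$ for some $j\ge1$. By the binomial theorem, the coefficient of $\sqrt5$ on the right has the same $5$-adic valuation as $j$. Hence $j\ge5^k$. Every witness therefore has length $2^{\Omega(\sqrt D)}$, in a database of size $O(D)$.

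**Some bound on the number of forms is necessary.** By the Davis–Putnam–Robinson–Matiyasevich theorem [6], one fixed system of equations of degree at most two, with one parameter, defines an undecidable set. Represent its unknowns by the numbers of times that paths traverse a loop, and its parameter by a label. This gives a fixed query whose evaluation is undecidable. The least number of quadratic forms at which undecidability begins is not determined here.
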